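\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\snr}{\mathrm{SNR}}
\newcommand{\mudiff}{\mu_{\mathrm{diff}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pE}{\widetilde{E}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Exact Cluster Recovery from Pairwise Distances:\\ The Polynomial-Time Threshold under Sub-Gaussian Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We observe the distances between $N$ points in $\R^d$, each a cluster center plus independent sub-Gaussian noise. Every cluster contains at least $N/\zeta$ points. We give a polynomial-time procedure that recovers all labels with high probability once the signal-to-noise ratio exceeds a constant times $\Psi\log^3N$, where
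\[
\Psi=\inf_{s\in\{1,2,\dots\}}\big\{\zeta^2(1+d^s/N)\big\}^{1/(2s)}.
\]
The noise law may change from point to point, the number of clusters is unknown, and only the minimum separation of the centers is constrained. Conversely, below a constant times $\Psi/\sqrt L$, no polynomial of degree $L$ separates data with one cluster from data with three. Up to logarithmic factors, and within the low-degree framework, this determines the computational threshold for all sample sizes and dimensions. It improves earlier guarantees by powers of $N$ in a range of regimes, and it differs from the threshold for spherical Gaussian noise.
\end{abstract}

\section{Motivation and Background}

A common way to cluster from pairwise distances is to compute coordinates by classical multidimensional scaling (CMDS) and then group the embedded points. Little, Xie and Sun \cite{LXS} asked how the signal-to-noise ratio ($\snr$) must scale with the sample size $N$ and the dimension $d$ for all labels to be recovered. Their model only requires the noise vectors to be independent, centered and sub-Gaussian. They showed that $\snr\gtrsim d^{1/2}\log N+d/N$ suffices for a bounded number of clusters of comparable sizes with well-conditioned centers.

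The spherical Gaussian case has since been studied in great detail. Much less is known for the general model when clusters may be small. Let $N/\zeta$ be a lower bound on the cluster sizes, and ignore logarithms. Spectral and semidefinite methods succeed at $\snr\approx\zeta(1+d/N)^{1/2}$, and pairwise comparisons succeed at $\snr\approx d^{1/2}$. Methods based on higher moments reach small powers of $\zeta$, but only when $N$ is a large power of $d$. What can be done efficiently for a given triple $(N,d,\zeta)$ has remained unclear.

This paper answers the question up to logarithmic factors. The threshold is
\begin{equation}\label{eq:psi}
\Psi=\Psi(N,d,\zeta)=\inf_{s\in\{1,2,\dots\}}\big\{\zeta^2(1+d^s/N)\big\}^{1/(2s)}.
\end{equation}
The term $s=1$ is the spectral condition, and the limit $s\to\infty$ is the pairwise condition. As $N$ grows, $\Psi$ descends a staircase. Its flat steps have heights $\zeta^{1/s}$, and they are joined by slopes $d^{1/2}(\zeta^2/N)^{1/(2s)}$.

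For an example, take $d=N^{2/3}$ and $\zeta=N^{1/3}$. The spectral condition, the pairwise condition and the best bound on empirical moments all require $\snr\approx N^{1/3}$. We show that $N^{1/4}$ is enough in polynomial time, that low-degree polynomials fail below $N^{1/4}$, and that a polylogarithmic $\snr$ is enough with unlimited computation.

\subsection{Review of Classical Multidimensional Scaling}\label{sec:cmds}

Let $D^{(2)}$ be the matrix of squared distances between $x_1,\dots,x_N\in\R^d$, and let $J=I_N-11^\T/N$. Then $-JD^{(2)}J/2$ is the Gram matrix of the centered points. CMDS factors this matrix and usually keeps a few leading eigenvectors. We keep all of them and pad the coordinates with zeros to length $d$. This gives the points $O(x_i-\bar x)$ for an unknown orthogonal matrix $O$.

After a further, uniformly random rotation, $O$ is independent of the data. The model below is invariant under rotations, and our procedure uses only differences of points. We may therefore condition on $O$ and argue as if the $x_i$ were observed.

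\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix, and $\ip{A}{B}=\mathrm{tr}(A^\T B)$. The indicator vector of a set $S$ is $1_S$. For a finite set $\cU\subset\R^d$, put $\|x\|_{\cU}=\max_{u\in\cU}|\ip xu|$, with value $0$ if $\cU$ is empty. For a symmetric convex body $\cK\subset\R^{N\times d}$, let $\|Z\|_{\cK}=\inf\{t>0:Z\in t\cK\}$. Its Gaussian width is $W(\cK)=E\sup_{Z\in\cK}\ip GZ$, where $G$ has independent standard normal entries. The letters $C,c$ and the symbols $\lesssim,\gtrsim,\asymp$ refer to absolute constants. In the upper bounds we assume that $N$ exceeds an absolute constant.

\section{Model Formulation}

\subsection{A Probabilistic Model}\label{sec:model}

As in \cite{LXS}, the points are
\[
x_i=\mu_{\ell_i}+\epsilon_i,\qquad \ell_i\in\{1,\dots,k\},\quad 1\le i\le N.
\]
The labels and centers are deterministic. The vectors $\epsilon_i$ are independent and satisfy
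\[
E\exp\ip{u}{\epsilon_i}\le\exp(\sigma^2\|u\|^2/2)\qquad(u\in\R^d).
\]
They need not share a distribution or a covariance matrix. Cluster $a$ has $n_a\ge N/\zeta$ points, where $1\le\zeta\le N/2$. Define
\[
\mudiff=\min_{a\ne b}\|\mu_a-\mu_b\|,\qquad \snr=\mudiff^2/\sigma^2,\qquad m=\lceil N/\zeta\rceil,
\]
with $\mudiff=\infty$ when $k=1$. The procedure receives the distances and the numbers $d,\sigma,\zeta$, but not $k$. We rescale so that $\sigma=1$. Note that $1\le\Psi\le d^{1/2}$.

\subsection{A Convex Relaxation}\label{sec:relax}

A cluster can be missed if some $m$ noise vectors have a large average, since these look like a cluster themselves. Such averages are measured by pairing the noise matrix with the set
\[
\cK_0=\{1_Sv^\T:\ |S|\le m,\ \|v\|=1\}\subset\R^{N\times d}.
\]
We replace $\cK_0$ by a tractable convex superset. Suppose that $\log N<d\le N$, and let $q\ge2$ be the integer with $d^{q-1}\le N<d^q$.

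Consider polynomials in $w\in\R^N$ and $v\in\R^d$ of degree at most $2$ in $w$ and at most $2q$ in $v$. Let $\mathcal V$ consist of those of degree at most $1$ in $w$ and at most $q$ in $v$. A linear functional $\pE$ on the larger space is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\pE1=1$, and $\pE f^2\ge0$ for all $f\in\mathcal V$;
\item[(ii)] $\pE\{(\|v\|^2-1)f\}=0$ and $\pE\{(w_j^2-w_j)f\}=0$ for all $j$ and $f$, whenever these are defined;
\item[(iii)] $\pE\sum_jw_j\le m$.
\end{enumerate}
Let $\cK_*$ be the set of matrices with rows $\pE(w_jv^\T)$, $1\le j\le N$, as $\pE$ ranges over admissible functionals. It does not depend on the data. Evaluation at $(1_S,v)$ is admissible, so $\cK_0\subset\cK_*$.

\subsection{Exact Cluster Recovery}\label{sec:proc}

Put $\lambda=8(\log N)^{1/2}$. For each pair $i<i'$, we use the other $N-2$ points to build a list $\cU$ of at most $N^2$ vectors in the unit ball. We then define a new dissimilarity
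\[
\widehat D_{ii'}=\|x_i-x_{i'}\|_{\cU},
\]
and put $i$ and $i'$ in the same cluster if $\widehat D_{ii'}\le\lambda$. The list is built in one of three ways.

\medskip\noindent\textbf{Case A: $\zeta^2>N$ or $d\le\log N$.} Take all normalized nonzero differences of the $N-2$ points.

\medskip\noindent\textbf{Case B: $\zeta^2\le N$ and $\log N<d\le N$.} Let $T=\lceil2\log_2N\rceil+1$. Assign the $N-2$ points independently and uniformly to folds $F_0,\dots,F_T$. Set $\cK=\cK_*$, $\tau=C(\Psi\log N)^{1/2}$, $\theta_t=\{2(T-t)+4\}\lambda$ and $\cU_0=\emptyset$. In round $t=1,\dots,T$, let
\[
\cG_t=\{(j,l)\in F_t\times F_t:\ j\ne l,\ \|x_j-x_l\|_{\cU_{t-1}}\le\theta_t\}
\]
be the pairs that have not yet been told apart. Choose vectors $u_{jl}=-u_{lj}$ in the unit ball, zero outside $\cG_t$, that maximize
\begin{equation}\label{eq:prog}
\sum_{(j,l)\in\cG_t}\ip{x_j-x_l}{u_{jl}}-2m\tau\sum_{l\in F_t}\|U_l\|_{\cK}
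\end{equation}
to within additive error $1$. Here $U_l$ is the $N\times d$ matrix whose $j$th row is $u_{jl}^\T$. Obtain $\cU_t$ by adding the vectors $u_{jl}$, $(j,l)\in\cG_t$, to $\cU_{t-1}$. The final list is $\cU_T$.

\medskip\noindent\textbf{Case C: $\zeta^2\le N$ and $d>N$.} Form the same folds. Let $X_0$ be the centered data matrix of $F_0$, and put
\[
A=(X_0X_0^\T+dI)^{-1/2}X_0,
\]
padded with zero rows so that it maps $\R^d$ to $\R^N$. Run the rounds of Case B, in dimension $N$, on the points $Ax_j$ of the other folds. Replace each resulting vector $u$ by $A^\T u$.

\section{Main Results}

The upper bound has two parts. Theorem \ref{thm:width} controls the relaxation under Gaussian noise. Theorem \ref{thm:round} converts any such bound into separating directions under arbitrary sub-Gaussian noise. Together they give exact recovery (Theorem \ref{thm:main}). Theorem \ref{thm:lower} is the matching lower bound. All proofs are in Appendix \ref{app:main}.

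\begin{theorem}\label{thm:width}
Suppose that $\zeta^2\le N$ and $\log N<d\le N$. Then $\cK_*$ is a symmetric convex body with a semidefinite description of size $N^{O(1)}$. It lies in the Frobenius ball of radius $m^{1/2}$, and
\[
W(\cK_*)\lesssim m(\Psi\log N)^{1/2}.
\]
\end{theorem}

This does not follow from a bound on empirical moments. One Gaussian observation already contributes about $d^s$ to $\sup_{\|v\|=1}\sum_j\ip{\epsilon_j}v^{2s}$. H\"older's inequality therefore yields only $\{\zeta(1+d^s/N)\}^{1/s}$ in place of the $s$th term of \eqref{eq:psi}. We isolate the contribution of single observations, which replaces $d^s/N$ by its square root.

\begin{theorem}\label{thm:round}
Suppose that $\zeta^2\le N$. Let $\cK\supset\cK_0$ be a symmetric convex body in the Frobenius ball of radius $m^{1/2}$, with $W(\cK)\le m\omega$ for some $\omega\ge(\log N)^{1/2}$. Run the rounds of Case B with this $\cK$ and with $\tau=C_1\omega$. If $\snr\ge C_2\,\omega^2\log^2N$, then with probability $1-O(N^{-4})$,
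\[
\|\mu_a-\mu_b\|_{\cU_T}>3\lambda\qquad\text{for all }a\ne b.
\]
Here $C_1$ and $C_2$ are sufficiently large absolute constants.
\end{theorem}

The diameter of the set of centers plays no role, and neither do the eigenvalues of their Gram matrix.

\begin{theorem}\label{thm:main}
In the model of Section \ref{sec:model}, suppose that
\[
\snr\ge C\,\Psi\log^3N.
\]
Then with probability $1-O(N^{-1})$, we have $\widehat D_{ii'}\le\lambda$ whenever $\ell_i=\ell_{i'}$, and $\widehat D_{ii'}>2\lambda$ otherwise. In particular, all labels are recovered up to a permutation. The running time is polynomial in $N$ and $d$, with an absolute exponent.
\end{theorem}

As usual, we count arithmetic operations and allow polynomial dependence on the input precision when solving convex programs.

The lower bound concerns a testing problem. Under $\pr_0$, the points are independent $\mathcal N(0,I_d)$ vectors and form a single cluster.

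\begin{theorem}\label{thm:lower}
Let $\zeta\ge8$, $L\ge1$ and $0<\delta\le1$. Suppose that
\[
1\le\Delta^2\le\tfrac1{200}(\delta/L)^{1/2}\,\Psi.
\]
There is a law $\pr_1$ for $(x_1,\dots,x_N)$ with the following properties.
\begin{enumerate}
\item[(a)] Given the centers and labels, the points follow the noise model of Section \ref{sec:model} with three centers, $\mudiff=\Delta$ and $\sigma^2=2$. With probability at least $1-3e^{-N/(4\zeta)}$, each cluster has at least $N/\zeta$ points.
\item[(b)] Every polynomial $P$ of degree at most $L$ in the coordinates satisfies
\[
|E_1P-E_0P|\le(e^{3\delta}-1)^{1/2}\,\mathrm{var}_0(P)^{1/2}.
\]
\end{enumerate}
\end{theorem}

When $N/\zeta$ is large, any procedure with the guarantee of Theorem \ref{thm:main} at separation $\Delta$ would distinguish $\pr_0$ from $\pr_1$ by counting its clusters. Take $L$ polylogarithmic in $Nd$ and let $\delta\to0$ slowly. Part (b) then says that polynomials of degree $L$ have vanishing advantage at an $\snr$ within polylogarithmic factors of $\Psi$. This covers polynomials of degree $L/2$ in the squared distances. Such a bound is the standard evidence of computational hardness in high-dimensional statistics \cite{KWB}. It is not a proof against all algorithms, and the heuristic has known exceptions \cite{JV}.

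Evaluating \eqref{eq:psi} gives three regimes. In each, the displayed quantity times $C\log^3N$ suffices in polynomial time, and Theorem \ref{thm:lower} applies below it.

\begin{corollary}[Low Dimensional Regime]
If $N^{1/(s+1)}\le d\le N^{1/s}$ for an integer $s\ge2$, then
\[
\Psi\asymp\min\big\{\zeta^{1/s},\ d^{1/2}(\zeta^2/N)^{1/(2s+2)},\ d^{1/2}\big\}.
\]
\end{corollary}

\begin{corollary}[Moderate Dimensional Regime]
If $N^{1/2}\le d\le N$, then
\[
\Psi\asymp\min\big\{\zeta,\ (d\zeta)^{1/2}N^{-1/4},\ d^{1/2}\big\}.
\]
\end{corollary}

\begin{corollary}[High Dimensional Regime]
If $d\ge N$, then $\Psi\asymp d^{1/2}\min\{1,\zeta N^{-1/2}\}$.
\end{corollary}

Indeed, the $s$th term of \eqref{eq:psi} is within a factor $\sqrt2$ of $\zeta^{1/s}$ when $d^s\le N$, and of $d^{1/2}(\zeta^2/N)^{1/(2s)}$ when $d^s\ge N$. Both expressions are monotone in $s$.

\begin{remark}
The barrier is computational. The convex hull of $\cK_0$ has width at most $(md)^{1/2}+m\{2\log(eN)\}^{1/2}$, by Gaussian concentration and a union bound over $S$. Suppose that $\zeta^2\le N$ and $d\zeta\le N$. Using this hull in Theorem \ref{thm:round} gives exact recovery at $\snr\ge C\log^3N$, although not efficiently.
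\end{remark}

\section{Relationship with Existing Results for Exact Recovery}

For spherical Gaussian noise and few clusters of equal size, the exact recovery threshold is known with its sharp constant \cite{Ndaoud,CY}. Related results for principal components appear in \cite{AFW}. For sub-Gaussian noise, the relaxed $k$-means program attains the term $s=1$ of \eqref{eq:psi}, up to logarithms and a correction for unequal noise variances \cite{Royer,GV}. When $\zeta$ is bounded, these results have better logarithmic factors than ours. Our improvement concerns large $\zeta$.

Separations below the spectral scale were obtained from higher moments in \cite{HL,KSS,DKS18}, for Gaussian or Poincar\'e noise. Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT} extended them to all sub-Gaussian laws. Their work is the closest to ours, and we borrow its idea of applying Talagrand's comparison theorem to a sum-of-squares relaxation. These methods certify empirical moments and use $d^{O(s)}\mathrm{poly}(\zeta)$ observations. To our knowledge, the slopes of $\Psi$ with $2\le s<\infty$ had not been attained for general sub-Gaussian noise, nor had the dependence on $(N,d,\zeta)$ been matched by a lower bound.

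Low-degree thresholds for spherical Gaussian mixtures are studied in \cite{EGV,CV1,CV2}. In that model, a logarithmic or nearly logarithmic $\snr$ is achievable with polynomially many observations \cite{LL,DK}. The sub-Gaussian model is harder. If $d$, $\zeta$ and $N$ are polynomially related, then $\Psi$ is a power of $\zeta$. The noise densities in our lower bound are at most twice the standard Gaussian density.

Theorem \ref{thm:lower} uses the hidden-direction, moment-matching construction of \cite{DKS17}, with the likelihood computation of \cite{MW}. Statistical query bounds of the form $d^{\Omega(s)}$ for clustering were proved in this way in \cite{DKPZ}. Our version tracks the exact exponents.

Several other ingredients have precedents. The Cauchy--Schwarz step followed by a rearrangement of indices comes from tensor problems \cite{HSS,BM}. Certificates for Gaussian matrices with $d\gg N^{1/2}$ were studied in \cite{GHR}. Comparing two points along directions built from the others follows \cite{Bunea}. Program \eqref{eq:prog} resembles the dual of sum-of-norms clustering \cite{Hocking}.

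\section{Discussion}

The quantity $\Psi$ describes efficient exact recovery in the model of \cite{LXS} for all $N$, $d$ and $\zeta$, up to logarithms. The upper bound is unconditional, and the lower bound is for low-degree polynomials.

Several questions remain. The hard instances have two small clusters and one large one. Theorem \ref{thm:main} covers $\zeta$ clusters of equal size, but we have not shown that it is optimal in that special case for $s\ge2$. The logarithmic factors are probably not sharp, and the procedure needs upper bounds on $\sigma$ and $\zeta$. Its semidefinite programs are too large for routine use, so a fast method with the same threshold would be valuable. Finally, heavy-tailed noise would require a substitute for Talagrand's theorem.

\appendix
\renewcommand{\thesection}{S.\arabic{section}}
\bigskip
\noindent{\LARGE\bf Appendix}

\section{Proofs for Main Theorems}\label{app:main}

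Facts \ref{fact:tal}--\ref{fact:herm} are stated in Appendix \ref{app:known}. We repeatedly use the following consequence of the sub-Gaussian condition. If $j\ne l$ and $\|u\|\le1$, with $u$ independent of $(\epsilon_j,\epsilon_l)$, then
\begin{equation}\label{eq:tail}
\pr\{|\ip{\epsilon_j-\epsilon_l}{u}|>\lambda\}\le2e^{-\lambda^2/4}=2N^{-16}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:width}}

\noindent\emph{Basic properties.} Let $\pE$ be admissible. Condition (i) gives the Cauchy--Schwarz inequality on $\mathcal V$. It also gives $\pE(z^\T Mz)\le\|M\|\,\pE\|z\|^2$ for every square matrix $M$ and every vector $z$ with entries in $\mathcal V$. If $f$ is a polynomial in $v$ of degree at most $q$, applying (i) and (ii) to $w_jf$ and $(1-w_j)f$ gives
\begin{equation}\label{eq:w}
0\le\pE(w_jf^2)\le\pE f^2.
\end{equation}
Hence all moments of $\pE$ lie in $[-1,1]$, and $\cK_*$ is compact and convex. It is symmetric, by the substitution $v\mapsto-v$, and it has nonempty interior because it contains $\cK_0$. Moreover,
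\[
\sum_j\|\pE(w_jv)\|^2\le\sum_j\pE w_j\le m.
\]
Since $q\le\log N+1\le d+1$ and $d^q\le N^2$, we have $\dim\mathcal V\le(N+1)(d+1)^q\lesssim N^3$. This gives the semidefinite description.

\medskip\noindent\emph{Reduction to a multilinear form.} Let $G$ have rows $g_j$, and put $y_j=\ip{g_j}v$. Fix $G$ and an admissible $\pE$, and let $Z\in\cK_*$ be the associated matrix. For univariate polynomials $f$ of degree at most $2q$, define
\[
\Lambda(f)=\frac1m\sum_j\pE\{w_jf(y_j)\}.
\]
A nonnegative univariate polynomial is a sum of squares. By \eqref{eq:w}, $\Lambda$ is therefore nonnegative on nonnegative polynomials, and $\Lambda(1)\le1$.

Fix an even $p$ with $2\le p\le2q$, and put $\rho=\Lambda(y^p)^{1/p}$. For $t>0$, Young's inequality gives $y^2\le(2/p)t^{2-p}y^p+(1-2/p)t^2$. Letting $t\downarrow\rho$, we obtain
\begin{equation}\label{eq:rho}
\Lambda(y^2)\le\rho^2,\qquad \ip GZ=m\Lambda(y)\le m\rho.
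\end{equation}

By Fact \ref{fact:herm}, $\He_p(y)\ge(3/4)^{p/2}y^p$ when $|y|\ge4p^{1/2}$, and $|\He_p(y)|\le(16p)^{p/2}$ otherwise. Thus
\begin{equation}\label{eq:herm}
y^p\le2^p\{\He_p(y)+2(16p)^{p/2}\}\qquad(y\in\R).
\end{equation}

Realize $g_j=p^{-1/2}\sum_{h=1}^pg_j^{(h)}$ with independent standard Gaussian vectors $g_j^{(h)}$. Write $E_G$ for conditional expectation given $G$. The vectors $p^{1/2}g_j^{(h)}-g_j$ are independent of $G$. Each has covariance $(p-1)I_d$, and two with the same $j$ and different $h$ have cross-covariance $-I_d$. Wick's formula gives
\[
p^{p/2}E_G\prod_{h=1}^p\ip{g_j^{(h)}}v=\sum_{k=0}^{p/2}(-1)^k\binom p{2k}(2k-1)!!\;y_j^{p-2k}\|v\|^{2k}.
\]
The right side equals $\He_p(y_j)$ modulo $\|v\|^2-1$. The functional $\pE$ is held fixed under $E_G$, so \eqref{eq:herm} yields
\begin{equation}\label{eq:master}
\rho^p\le(Cp)^{p/2}\big(1+m^{-1}E_GQ\big),\qquad Q=\pE\sum_jw_j\prod_{h=1}^p\ip{g_j^{(h)}}v.
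\end{equation}

For $I\subset\{1,\dots,p\}$, define
\[
\psi_j^I=\bigotimes_{h\in I}g_j^{(h)},\qquad \Gamma(I)=\Big\|\sum_j\psi_j^I(\psi_j^I)^\T\Big\|.
\]
If $|I|\le q$, then \eqref{eq:w} and (ii) imply
\begin{equation}\label{eq:gam}
\sum_j\pE\Big\{w_j\prod_{h\in I}\ip{g_j^{(h)}}v^2\Big\}\le\Gamma(I).
\end{equation}
We now make two choices of $p$. Each bounds $\rho$ by a function of $G$ alone, so the supremum over $\pE$ can be taken before the expectation over $G$.

\medskip\noindent\emph{The flat step.} Take $s=q-1$ and $p=2s$. Split the product in $Q$ into two halves $I$ and $I'$. The inequality $2ff'\le f^2+f'^2$, with \eqref{eq:w} and \eqref{eq:gam}, gives $Q\le\{\Gamma(I)+\Gamma(I')\}/2$. Since $d^s\le N$, Lemma \ref{lem:rmt} bounds the mean of the right side by $C^sN\log N$. By \eqref{eq:master} and Jensen's inequality,
\begin{equation}\label{eq:flat}
E\sup_{\pE}\rho^2\lesssim s(\zeta\log N)^{1/s}\lesssim\zeta^{1/(q-1)}\log N.
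\end{equation}
The last step uses $s(\log N)^{1/s}\lesssim\log N$ for $1\le s\le\log N$.

\medskip\noindent\emph{The slope.} Take $s=q\ge2$. Let $r\in\{0,1\}$ be such that $p=s+r$ is even. Put $\psi_j=\psi_j^{\{1,\dots,s-1\}}$ and
\[
a_j=w_j\ip{g_j^{(p)}}v^r,\qquad \pi_j=\ip{\psi_j}{v^{\otimes(s-1)}},\qquad \beta=\sum_ja_j\pi_jg_j^{(s)}.
\]
The entries of $\beta$ have degree $p-1\le q$ in $v$, so they lie in $\mathcal V$. Hence $Q=\pE\ip\beta v\le(\pE\|\beta\|^2)^{1/2}$. With $z=a\otimes v^{\otimes(s-1)}$, whose entries also lie in $\mathcal V$, we have the polynomial identity
\[
\|\beta\|^2=d\sum_ja_j^2\pi_j^2+z^\T Mz,
\]
where
\begin{equation}\label{eq:M}
M=\sum_{j,l}\big\{\ip{g_j^{(s)}}{g_l^{(s)}}-d\,1_{j=l}\big\}\,e_je_l^\T\otimes\psi_l\psi_j^\T.
\end{equation}
The $(j,l)$ block contains $\psi_l\psi_j^\T$ rather than $\psi_j\psi_l^\T$. The two give the same quadratic form in $z$, and this order makes $\|M\|$ small.

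Let $I=\{1,\dots,p\}\setminus\{s\}$. By \eqref{eq:gam} and (ii),
\[
Q\le\{d\,\Gamma(I)\}^{1/2}+\big(\|M\|\,\pE\|a\|^2\big)^{1/2}.
\]
If $r=0$, then $\pE\|a\|^2\le m$. If $r=1$, then \eqref{eq:rho} gives
\[
E_G\pE\|a\|^2=m\Lambda\{(y^2+p-1)/p\}\le m(1+\rho^2).
\]
By the Cauchy--Schwarz inequality for $E_G$, \eqref{eq:master} becomes
\[
\rho^p\le(Cp)^{p/2}\Big[1+\Big\{\frac{d\,E_G\Gamma(I)}{m^2}\Big\}^{1/2}+\Big(\frac{E_G\|M\|}m\Big)^{1/2}(1+\rho^2)^{r/2}\Big].
\]
Either $\rho\le1$, or we may bound $(1+\rho^2)^{r/2}$ by $2\rho^r$ and keep the largest of the three terms. Since $p-r=s$ and $p^{p/s}\lesssim s$, in both cases
\begin{equation}\label{eq:three}
\rho^2\lesssim s\Big[1+\Big\{\frac{d\,E_G\Gamma(I)}{m^2}\Big\}^{1/p}+\Big(\frac{E_G\|M\|}m\Big)^{1/s}\Big].
\end{equation}

Put $\Psi'=d^{1/2}(\zeta^2/N)^{1/(2s)}$, which is at least $1$. Lemma \ref{lem:rmt} gives
\[
E\|M\|/m\le C^s(\Psi')^s\log^{3/2}N.
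\]
Since $d^{p-1}\le Nd^r$, it also gives
\[
d\,E\Gamma(I)/m^2\le C^s(\zeta^2/N)d^{1+r}\log N\le C^s(\Psi')^p\log N.
\]
Here we used $1+r\le p/2$, $p\le2s$ and $\zeta^2\le N$. Apply Jensen's inequality to \eqref{eq:three}, and use $s(\log N)^{2/s}\lesssim\log N$ for $2\le s\le\log N+1$. This gives
\begin{equation}\label{eq:slope}
E\sup_{\pE}\rho^2\lesssim\Psi'\log N.
\end{equation}

\medskip\noindent\emph{Conclusion.} The terms of \eqref{eq:psi} with $s\le q-1$ are at least $\zeta^{1/(q-1)}$. Because $\zeta^2\le N$, those with $s\ge q$ are at least $\Psi'$. Therefore $\min\{\zeta^{1/(q-1)},\Psi'\}\le\Psi$. The theorem follows from \eqref{eq:rho}, \eqref{eq:flat} and \eqref{eq:slope}.\qed

\subsection{Proof of Theorem \ref{thm:round}}

Every cluster has $n_a\ge N^{1/2}$ points. By Chernoff's bound, with probability $1-O(N^{-4})$,
\begin{equation}\label{eq:folds}
\frac{n_a}{4T}\le|\{j\in F_t:\ell_j=a\}|\le\frac{2n_a}T\qquad\text{for all $a$ and all }0\le t\le T.
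\end{equation}
Fix an assignment to folds that satisfies \eqref{eq:folds}. Let $H$ have rows $\epsilon_j^\T$ for $j\in F_1\cup\dots\cup F_T$, and zero rows elsewhere. Its rows are independent, so it satisfies the hypothesis of Fact \ref{fact:tal} as a vector in $\R^{Nd}$. If $C_1$ is large enough, then with probability $1-O(N^{-4})$,
\begin{equation}\label{eq:noise}
|\ip HZ|\le m\tau\|Z\|_{\cK}\qquad\text{for all }Z.
\end{equation}
The list $\cU_{t-1}$ is independent of the noise in $F_t$. By \eqref{eq:tail}, with probability $1-O(N^{-4})$,
\begin{equation}\label{eq:fresh}
\|\epsilon_j-\epsilon_l\|_{\cU_{t-1}}\le\lambda\qquad(1\le t\le T;\ j,l\in F_t).
\end{equation}
The rest of the argument is deterministic.

For $1\le t\le T+1$, define a set of ordered pairs of clusters and a potential by
\[
\cA_t=\{(a,b):a\ne b,\ \|\mu_a-\mu_b\|_{\cU_{t-1}}\le\theta_t+\lambda\},\qquad \Phi_t=\sum_{(a,b)\in\cA_t}n_an_b.
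\]
These sets decrease with $t$. We claim that $\Phi_{t+1}\le\Phi_t/2$. To prove this we may assume that $\Phi_t>0$, so that $\Phi_t\ge N$.

Write $\delta_{jl}=\mu_{\ell_j}-\mu_{\ell_l}$. For any feasible family $(u_{jl})$, antisymmetry gives
\[
\sum_{\cG_t}\ip{\epsilon_j-\epsilon_l}{u_{jl}}=2\sum_l\ip H{U_l}.
\]
By \eqref{eq:noise}, the objective \eqref{eq:prog} therefore lies between
\begin{equation}\label{eq:sandwich}
\sum_{\cG_t}\ip{\delta_{jl}}{u_{jl}}-4m\tau\sum_l\|U_l\|_{\cK}\qquad\text{and}\qquad\sum_{\cG_t}\ip{\delta_{jl}}{u_{jl}}.
\end{equation}

Consider the feasible family with $u^*_{jl}=\delta_{jl}/\|\delta_{jl}\|$ when $(j,l)\in\cG_t$ and $\ell_j\ne\ell_l$, and $u^*_{jl}=0$ otherwise. By \eqref{eq:fresh}, $u^*_{jl}\ne0$ implies $(\ell_j,\ell_l)\in\cA_t$. The nonzero rows of $U_l^*$ that belong to cluster $a$ are all equal. They form a sum of at most $\lceil n_a/m\rceil\le2n_a/m$ elements of $\cK_0$. With \eqref{eq:folds}, this gives
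\[
\sum_{l\in F_t}\|U_l^*\|_{\cK}\le\sum_{(a,b)\in\cA_t}\frac{2n_a}m\cdot\frac{2n_b}T=\frac{4\Phi_t}{mT}.
\]
Apply the lower bound in \eqref{eq:sandwich} to $u^*$ and the upper bound to the computed solution $u$. We obtain
\begin{equation}\label{eq:deficit}
\sum_{\cG_t}\big(\|\delta_{jl}\|-\ip{\delta_{jl}}{u_{jl}}\big)\le\frac{16\tau\Phi_t}T+1\le\frac{17\tau\Phi_t}T.
\end{equation}
Every summand on the left is nonnegative.

Now let $(a,b)\in\cA_{t+1}$. Then $\|\mu_a-\mu_b\|_{\cU_t}\le\theta_t-\lambda$. Since $\cU_{t-1}\subset\cU_t$, \eqref{eq:fresh} shows that every pair $(j,l)$ in $F_t$ with labels $(a,b)$ belongs to $\cG_t$. There are at least $n_an_b/(16T^2)$ such pairs. For each of them $u_{jl}\in\cU_t$, so
\[
\ip{\delta_{jl}}{u_{jl}}\le\theta_1\le\mudiff/2.
\]
The last inequality holds because $\theta_1^2\lesssim\log^3N$ and $C_2$ is large. Each such pair therefore contributes at least $\mudiff/2$ to \eqref{eq:deficit}. Consequently,
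\[
\Phi_{t+1}\le\frac{544\,T\tau}{\mudiff}\,\Phi_t\le\frac{\Phi_t}2
\]
for $C_2$ large, which proves the claim.

Since $\Phi_1\le N^2$, we get $\Phi_{T+1}<1$, so $\cA_{T+1}$ is empty. As $\theta_{T+1}+\lambda=3\lambda$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:main}}

Fix $i<i'$. The list $\cU$ is independent of $(\epsilon_i,\epsilon_{i'})$. By \eqref{eq:tail}, $\|\epsilon_i-\epsilon_{i'}\|_{\cU}\le\lambda$ with probability $1-O(N^{-4})$. This settles the case $\ell_i=\ell_{i'}$.

Suppose that $\ell_i\ne\ell_{i'}$. It suffices to show that
\begin{equation}\label{eq:goal}
\|\mu_{\ell_i}-\mu_{\ell_{i'}}\|_{\cU}>3\lambda
\end{equation}
with probability $1-O(N^{-4})$. A union bound over pairs then completes the proof.

\medskip\noindent\emph{Case A.} If $\zeta^2>N$, then $\Psi\ge d^{1/2}$. So in this case $\mudiff^2$ exceeds a large multiple of $\log N+(d\log N)^{1/2}$. Each cluster has at least two points, so we can choose $j\ne i$ and $l\ne i'$ with $\ell_j=\ell_i$ and $\ell_l=\ell_{i'}$. Put $\delta=\mu_{\ell_i}-\mu_{\ell_{i'}}$ and $\eta=\epsilon_j-\epsilon_l$.

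By \eqref{eq:tail} and Fact \ref{fact:tal} for the unit ball, with probability $1-O(N^{-4})$,
\[
|\ip\eta\delta|\le\|\delta\|^2/2,\qquad \|\eta\|^2\lesssim d+\log N.
\]
The list contains $u=(\delta+\eta)/\|\delta+\eta\|$, and
\[
\ip\delta u\ge\frac{\|\delta\|^2/2}{\|\delta\|+C(d+\log N)^{1/2}}>3\lambda.
\]

\medskip\noindent\emph{Case B.} Combine Theorems \ref{thm:width} and \ref{thm:round}, with $\omega=C(\Psi\log N)^{1/2}$.

\medskip\noindent\emph{Case C.} Since $\zeta^2\le N<d$, every term of \eqref{eq:psi} is at least $\zeta(d/N)^{1/2}$. Thus
\[
\mudiff^2\ge K\zeta(d/N)^{1/2},\qquad K=C\log^3N.
\]
Fix an assignment to folds that satisfies \eqref{eq:folds}. For $a\ne b$, put $\delta=\mu_a-\mu_b$. Let $y\in\R^{F_0}$ be the difference of the uniform probability vectors on the members of clusters $a$ and $b$ in $F_0$. Then $\|y\|^2\le8T\zeta/N\le1$.

The entries of $y$ sum to zero, so $X_0^\T y=\delta+\eta$, where $\eta$ is sub-Gaussian with parameter $\|y\|$. With probability $1-O(N^{-4})$, for all $a\ne b$,
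\[
|\ip\eta\delta|\le\|\delta\|^2/2,\qquad \|\eta\|^2\lesssim d\|y\|^2.
\]
Pairing $A\delta$ with $(X_0X_0^\T+dI)^{1/2}y$ and using the Cauchy--Schwarz inequality gives
\[
\|A\delta\|^2\ge\frac{\ip{\delta+\eta}{\delta}^2}{\|\delta+\eta\|^2+d\|y\|^2}\gtrsim\min\Big\{\|\delta\|^2,\ \frac{N\|\delta\|^4}{dT\zeta}\Big\}\gtrsim K\zeta.
\]

Condition on the points of $F_0$. Since $\|A\|\le1$, the remaining points $Ax_j$ follow the model in dimension $N$, with $\sigma=1$ and centers $A\mu_a$. Also $\Psi(N,N,\zeta)\le\sqrt2\,\zeta$. The proof of Theorem \ref{thm:round} uses only the points of $F_1,\dots,F_T$, so the argument of Case B applies. It gives \eqref{eq:goal}, because $\ip{A\delta}u=\ip\delta{A^\T u}$.

\medskip\noindent\emph{Running time.} The objective \eqref{eq:prog} is concave on a product of balls. By Theorem \ref{thm:width}, the norms in it are values of semidefinite programs of size $N^{O(1)}$. The ellipsoid method therefore finds a feasible point within additive error $1$ in polynomial time. At most $N^2T$ such programs are solved. The other steps are standard matrix computations.\qed

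\subsection{Proof of Theorem \ref{thm:lower}}

Put $c=1/200$, $d'=\delta d/L$ and $\beta=2/\zeta\le1/4$. Since $d'\le d$, we have $\Psi(N,d',\zeta)\ge(d'/d)^{1/2}\Psi$. Hence $1\le\Delta^2\le c\Psi(N,d',\zeta)$. In particular $d'\ge c^{-2}$, and
\begin{equation}\label{eq:Delta}
\beta^2\Delta^{4s}\le4c^{2s}\{1+(d')^s/N\}\qquad(s=1,2,\dots).
\end{equation}
Let $s_0\ge0$ be the integer with $(d')^{s_0}\le N<(d')^{s_0+1}$. Let $\gamma$ be the standard Gaussian measure on $\R$.

\medskip\noindent\emph{Matching moments.} We construct an even function $f$ with $|f|\le1$, $\int f\,d\gamma=0$ and
\begin{equation}\label{eq:match}
\int f\,\He_{2s}\,d\gamma=-\frac{2\beta\Delta^{2s}}{1-2\beta}\qquad(1\le s\le s_0).
\end{equation}
If $s_0=0$, take $f=0$. Otherwise define a linear functional $\phi$ on polynomials of degree at most $2s_0$. Let $\phi(\He_{2s})$ be the right side of \eqref{eq:match} for $1\le s\le s_0$, and let $\phi$ vanish on constants and on odd polynomials.

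Use Parseval's identity, $\Delta\ge1$, Fact \ref{fact:herm} and \eqref{eq:Delta}. For every polynomial $P$ of degree at most $2s_0$, they give
\[
|\phi(P)|\le4\beta\Delta^{2s_0}\|P\|_{L^2(\gamma)}\le12(9c)^{s_0}\|P\|_{L^1(\gamma)}\le\|P\|_{L^1(\gamma)}.
\]
By the Hahn--Banach theorem, $\phi$ is represented by a function bounded by $1$. Its even part is the required $f$.

\medskip\noindent\emph{The alternative.} Let $\nu_0$ have density $1+f$ with respect to $\gamma$, and put
\[
\nu=(1-2\beta)\nu_0+\beta\,\mathcal N(\Delta,1)+\beta\,\mathcal N(-\Delta,1).
\]
Under $\pr_1$, draw $v$ uniformly from the unit sphere. Given $v$, the points are independent. Each has law $\nu$ along $v$ and an independent standard Gaussian component orthogonal to $v$. The centers are $0$ and $\pm\Delta v$.

The law $\nu_0$ is symmetric, so
\[
\int e^{tx}\,d\nu_0=1+\int(\cosh tx-1)\,d\nu_0\le1+2(e^{t^2/2}-1)\le e^{t^2}.
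\]
Thus the noise is sub-Gaussian with $\sigma^2=2$. Each label has probability at least $2/\zeta$, and Chernoff's bound completes the proof of (a).

\medskip\noindent\emph{Low-degree likelihood ratio.} Let $h_t=\He_t/(t!)^{1/2}$, and put $\alpha_t=\int h_t\,d\nu$ and $f_t=\int h_tf\,d\gamma$. The mean of $\He_t$ under $\mathcal N(\Delta,1)$ is $\Delta^t$. Hence $\alpha_t=0$ for odd $t$, and also for $1\le t\le2s_0$ by \eqref{eq:match}. For $s>s_0$, \eqref{eq:Delta} gives
\begin{equation}\label{eq:alpha}
\alpha_{2s}^2\le2f_{2s}^2+8\beta^2\Delta^{4s}\le2f_{2s}^2+64c^{2s}(d')^s/N.
\end{equation}

Given $v$, the likelihood ratio with respect to $\pr_0$ is $\prod_i\sum_t\alpha_th_t(\ip{x_i}v)$. For unit vectors $v$ and $v'$,
\[
E_0\{h_t(\ip xv)h_{t'}(\ip x{v'})\}=1_{t=t'}\ip v{v'}^t.
\]
Let $R_L$ be the projection of $d\pr_1/d\pr_0$ onto polynomials of degree at most $L$. With $v'$ an independent copy of $v$, we get
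\[
E_0R_L^2=\sum_{t_1+\dots+t_N\le L}\ \prod_i\alpha_{t_i}^2\cdot E\ip v{v'}^{t_1+\dots+t_N}.
\]
Only even $t_i$ contribute. For $2k\le L$,
\[
E\ip v{v'}^{2k}=\frac{(2k-1)!!}{d(d+2)\cdots(d+2k-2)}\le(L/d)^k=(\delta/d')^k.
\]
Insert this bound and drop the constraint on $t_1+\dots+t_N$. Then use \eqref{eq:alpha}, $\sum_tf_t^2\le1$ and $N<(d')^{s_0+1}$ to obtain
\[
E_0R_L^2\le\exp\Big\{N\sum_{s>s_0}\alpha_{2s}^2(\delta/d')^s\Big\}\le\exp\Big(2\delta+64\delta\sum_{s\ge1}c^{2s}\Big)\le e^{3\delta}.
\]
Finally, $E_1P-E_0P=E_0\{(R_L-1)(P-E_0P)\}$. The Cauchy--Schwarz inequality gives (b).\qed

\section{A Random Matrix Lemma}

\begin{lemma}\label{lem:rmt}
In the setting of the proof of Theorem \ref{thm:width}, if $1\le|I|\le q$, then
\[
E\Gamma(I)\le C^{|I|}(N+d^{|I|})\log N.
\]
The matrix $M$ in \eqref{eq:M}, for which $s=q$, satisfies
\[
E\|M\|\le C^s(Nd^s)^{1/2}\log^{3/2}N.
\]
\end{lemma}

\begin{proof}
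Let $R=\max_{j,h}\|g_j^{(h)}\|$. Since $d>\log N$ and $q\le\log N+1$, Gaussian concentration gives $ER^{2k}\le(Cd)^k$ for $k\le q$. The vectors $\psi_j^I$ are independent with identity second moment matrix. Their dimension is at most $N^2$, and $\|\psi_j^I\|^2\le R^{2|I|}$. The first claim follows from Fact \ref{fact:tropp}(a).

For the second claim, condition on the $\psi_j$. Let $G_1$ have rows $\xi_j=g_j^{(s)}$, and let $G_2$ be an independent copy with rows $\xi_j'$. The matrix $M$ is a linear function of $G_1G_1^\T-dI$, which is the mean of $G_1G_1^\T-G_2G_2^\T$ over $G_2$. By rotation invariance, the latter matrix has the law of $G_1G_2^\T+G_2G_1^\T$. Jensen's inequality gives $E\|M\|\le2E\|M'\|$, where
\[
M'=\sum_{l=1}^N\sum_{\alpha=1}^d\xi'_{l\alpha}B_{l\alpha},\qquad B_{l\alpha}=\sum_j\xi_{j\alpha}\,e_je_l^\T\otimes\psi_l\psi_j^\T.
\]
Given the $\psi_j$ and $G_1$, this is a Gaussian matrix series of dimension $Nd^{s-1}\le N^2$. Direct multiplication gives
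\begin{align*}
\sum_{l,\alpha}B_{l\alpha}^\T B_{l\alpha}&=\Big(\sum_l\|\psi_l\|^2e_le_l^\T\Big)\otimes\Big(\sum_j\|\xi_j\|^2\psi_j\psi_j^\T\Big),\\
\sum_{l,\alpha}B_{l\alpha}B_{l\alpha}^\T&=\Big(\sum_{j,j'}\ip{\xi_j}{\xi_{j'}}\ip{\psi_j}{\psi_{j'}}e_je_{j'}^\T\Big)\otimes\Big(\sum_l\psi_l\psi_l^\T\Big).
\end{align*}
Write $\Gamma_k=\Gamma(\{1,\dots,k\})$. The first matrix has norm at most $R^{2s}\Gamma_{s-1}$. The first factor of the second is the Gram matrix of the vectors $\psi_j\otimes\xi_j$, so the second matrix has norm $\Gamma_s\Gamma_{s-1}$. By Fact \ref{fact:tropp}(b) and the Cauchy--Schwarz inequality,
\[
E\|M'\|\lesssim(\log N)^{1/2}\big\{(ER^{2s}+E\Gamma_s)\,E\Gamma_{s-1}\big\}^{1/2}.
\]
The first claim and $d^{s-1}\le N<d^s$ complete the proof.
\end{proof}

\section{Known Results}\label{app:known}

\begin{fact}[Talagrand's comparison theorem; {\cite[Section 8.6]{Vershynin}}]\label{fact:tal}
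Let $h\in\R^n$ satisfy $E\exp\ip hu\le\exp(\|u\|^2/2)$ for all $u$. Let $K\subset\R^n$ be bounded and symmetric, and let $g$ be standard Gaussian. For $t\ge0$, with probability at least $1-2e^{-t^2}$,
\[
\sup_{z\in K}|\ip hz|\le C\Big(E\sup_{z\in K}\ip gz+t\sup_{z\in K}\|z\|\Big).
\]
\end{fact}

\begin{fact}[\cite{Tropp16,Tropp15}]\label{fact:tropp}
All matrices below are $n\times n$.
\begin{enumerate}
\item[(a)] If the $Y_j$ are independent and positive semidefinite, then
\[
E\Big\|\sum_jY_j\Big\|\lesssim\Big\|\sum_jEY_j\Big\|+\log(2n)\,E\max_j\|Y_j\|.
\]
\item[(b)] If the $B_j$ are fixed and the $\gamma_j$ are independent standard normal variables, then
\[
E\Big\|\sum_j\gamma_jB_j\Big\|\le\{2\log(2n)\}^{1/2}\max\Big\{\Big\|\sum_jB_jB_j^\T\Big\|,\Big\|\sum_jB_j^\T B_j\Big\|\Big\}^{1/2}.
\]
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Szego,Janson}]\label{fact:herm}
Let $\He_p$ be the monic Hermite polynomial of degree $p$ for the standard Gaussian measure $\gamma$. Its zeros are real, symmetric about $0$, and at most $2p^{1/2}$ in absolute value. Every polynomial $P$ of degree at most $p$ satisfies $\|P\|_{L^4(\gamma)}\le3^{p/2}\|P\|_{L^2(\gamma)}$. By H\"older's inequality, it follows that $\|P\|_{L^2(\gamma)}\le3^p\|P\|_{L^1(\gamma)}$.
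\end{fact}

\end{document}
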